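\documentclass[12pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[left=2cm,right=2cm,top=3cm,bottom=3cm]{geometry}
\numberwithin{equation}{section}
\allowdisplaybreaks

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Corollary}[Theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{Definition}[Theorem]{Definition}

\newcommand{\vr}{\varrho}
\newcommand{\vt}{\vartheta}
\newcommand{\vu}{\mathbf{u}}
\newcommand{\vv}{\mathbf{v}}
\newcommand{\vz}{\mathbf{z}}
\newcommand{\vU}{\mathbf{U}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\bS}{\mathbb{S}}
\newcommand{\bT}{\mathbb{T}}
\newcommand{\Div}{\operatorname{div}}
\newcommand{\ep}{\varepsilon}
\newcommand{\Ov}[1]{\overline{#1}}
\newcommand{\jy}{\langle y\rangle}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cO}{\mathcal{O}}
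\newcommand{\tn}[1]{|\!|\!|#1|\!|\!|}

\begin{document}

\title{\bf FINITE-TIME IMPLOSION IN TEMPERATURE-DRIVEN COMPRESSIBLE FLUID FLOWS}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We consider the three-dimensional Navier--Stokes--Fourier system with the constitutive relations under which the Rayleigh--B\'enard problem is known to have global weak solutions and a global attractor. The gas is degenerate at high density, radiation is included, and the viscosity and heat conductivity grow like $\vt^\Lambda$ and $\vt^\beta$. We prove that smooth solutions blow up in finite time whenever $\beta\ge2$ and $\beta+1>(5+2\sqrt3)\Lambda$. This holds for every boundary temperature, gravitational potential and total mass, and the initial data leading to blow up are dense in the energy topology. The singularity is not adiabatic. Heat conduction keeps the collapsing gas degenerate, and thereby keeps the viscosity too weak to stop the collapse.
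\end{abstract}

{\small\noindent{\bf 2020 Mathematics Subject Classification:} 35Q30, 35B44, 76N06 (primary); 35Q79, 35B41 (secondary)}

\section{Introduction}

The Rayleigh--B\'enard problem describes a layer of gas held between two plates of prescribed temperature and exposed to gravity. The density $\vr$, the velocity $\vu$ and the absolute temperature $\vt$ of the gas obey the \emph{Navier--Stokes--Fourier system}
\begin{align}
\partial_t\vr+\Div(\vr\vu)&=0,\label{i1}\\
\partial_t(\vr\vu)+\Div(\vr\vu\otimes\vu)+\nabla p&=\Div\bS+\vr\nabla G,\label{i2}\\
\partial_t(\vr e)+\Div(\vr e\vu)-\Div(\kappa(\vt)\nabla\vt)&=\bS:\nabla\vu-p\Div\vu,\label{i3}
\end{align}
with the viscous stress
\[
\bS=2\mu(\vt)\mathbb D_0\vu+\eta(\vt)\Div\vu\,\mathbb I,\qquad
\mathbb D_0\vu=\tfrac12(\nabla\vu+\nabla\vu^t)-\tfrac13\Div\vu\,\mathbb I .
\]
The domain $\Omega$ is the horizontally periodic slab of height $2H$ in three dimensions. Any smooth bounded domain in $\R^3$ may be used instead. The boundary conditions are
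\begin{equation}\label{i4}
\vu|_{\partial\Omega}=0,\qquad \vt|_{\partial\Omega}=\vt_B .
\end{equation}
The functions $G$ and $\vt_B>0$ are smooth, independent of time, and otherwise arbitrary. In the classical problem, $G=-x_3$ and $\vt_B$ is constant on each plate.

The statistical theory of this problem is formulated in terms of weak solutions. We ask whether these solutions can really become singular, and we show that they can.

\subsection{Available analytical results}

Global weak solutions of \eqref{i1}--\eqref{i4} for large data, and their weak--strong uniqueness, are due to Chaudhuri and Feireisl \cite{CF}, see also \cite{FN2}. Feireisl and \'Swierczewska-Gwiazda \cite{FS} obtained a bounded absorbing set, a trajectory attractor and stationary statistical solutions. These results rest on constitutive relations going back to Feireisl and Novotn\'y \cite{FN1}. The pressure contains a degenerate part $p_\infty\vr^{5/3}$ and a radiative part $\frac a3\vt^4$, and
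\[
\mu(\vt)\approx1+\vt^\Lambda,\qquad\kappa(\vt)\approx1+\vt^\beta ,
\]
with $\Lambda=1$, $\beta>6$ in \cite{FS}. These terms supply the \emph{a priori} estimates of the theory. To our knowledge, it has been open whether they also prevent singularities.

Several further results assume that no singularity occurs. Feireisl, Luk\'a\v cov\'a-Medvi\v dov\'a, She and Yuan \cite{FLSY1} prove convergence of numerical attractors for the perfect gas under the hypothesis that $\vr$, $\vu$, $\vt$ stay in a fixed compact range, see also \cite{FLSY2}. Upper bounds of the same kind imply regularity \cite{BFM}.

Blow up for barotropic viscous fluids was discovered by Merle, Rapha\"el, Rodnianski and Szeftel \cite{MRRS}. It was extended to $\gamma=7/5$ by Buckmaster, Cao-Labora and G\'omez-Serrano \cite{BCG}, to non-radial data by Cao-Labora, G\'omez-Serrano, Shi and Staffilani \cite{CGSS}, and to $\gamma=5/3$ by Shao, Wang, Wei and Zhang \cite{SWWZ}. Chen, Liu and Zhu \cite{CLZ} allow viscosities growing like a small power of the density. The closest result to ours is that of Gu and Huang \cite{GH}, who construct radial implosions for the full heat-conducting system with \emph{constant} transport coefficients.

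These constructions treat all dissipative terms as perturbations of an adiabatic collapse. For a monatomic gas, at distance $R$ from the singularity,
\begin{equation}\label{i5}
\vr\approx R^{-3(r-1)},\qquad|\vu|\approx R^{1-r},\qquad r<3-\sqrt3,
\end{equation}
and adiabatic compression gives $\vt\approx R^{-2(r-1)}$. Viscosity and conduction are then negligible only if $\Lambda,\beta<(2-\sqrt3)/2<0.14$. Moreover, the radiation pressure exceeds that of the gas. An adiabatic implosion of this kind is therefore incompatible with the hypotheses of \cite{CF,FN1,FS}.

\subsection{Objectives addressed in the present paper}

We construct singularities for these constitutive relations, see Theorem~\ref{MT}. The mechanism can be read off from the scaling. Suppose that \eqref{i5} holds and that conduction \emph{dominates} the heat balance. Equating conduction with viscous heating gives $\vt^{\beta+1}R^{-2}\approx\vt^\Lambda R^{-2r}$, that is,
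\begin{equation}\label{i6}
\vt\approx R^{-m},\qquad m=\frac{2(r-1)}{\beta+1-\Lambda}.
\end{equation}
This is far below the adiabatic temperature, so the degenerate pressure drives the motion. The local Reynolds number $\vr|\vu|R/\mu(\vt)$ is of order $R^{-(4r-5-\Lambda m)}$. It diverges for $r$ close to $3-\sqrt3$ exactly when $\beta+1>(5+2\sqrt3)\Lambda$.

We use the Euler profile of \cite{SWWZ}. The scheme of the stability proof, namely repulsivity, dissipativity modulo compact terms and a topological choice of the unstable modes, comes from \cite{MRRS,BCG,CGSS}. Weighted Sobolev spaces were used for these profiles in \cite{CCSV}. The new element is the treatment of the temperature, which is not a perturbation of any Euler flow. We trap it between two barriers, as is done for sublinear elliptic equations \cite{BK}. We then estimate its derivatives on the diffusive time scale, which is much shorter than the time scale of the collapse.

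\subsection{Organization of the paper}

Section~\ref{M} contains the hypotheses and the main results. The Euler profile is introduced in Section~\ref{E}, and its linear stability is studied in Section~\ref{L}. The \emph{a priori} estimates are derived in Section~\ref{A}. The proofs are completed in Section~\ref{P}, and Section~\ref{S} lists what remains open.

\section{Main results}\label{M}

We write $f\lesssim g$ if $f\le Cg$, and $f\approx g$ if $f\lesssim g\lesssim f$.

\subsection{Constitutive relations}

Following \cite{FN1,FS}, we take
\[
p=\vt^{5/2}P(Z)+\frac a3\vt^4,\qquad \vr e=\frac32\vt^{5/2}P(Z)+a\vt^4,\qquad Z=\frac{\vr}{\vt^{3/2}},\qquad a\ge0 .
\]
The specific heat of the gas is $c_v(Z)=\frac9{4Z}\left(\frac53P(Z)-ZP'(Z)\right)$.

\medskip\noindent{\bf Hypothesis (H).} The functions $P,\mu,\eta,\kappa$ are smooth on $(0,\infty)$, with $P',\mu,\kappa>0$ and $\eta\ge0$. There are $\Lambda,\beta\ge0$ such that, for every $j\ge0$,
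\begin{gather*}
0<c_v\lesssim1,\qquad \lim_{Z\to\infty}\frac{P(Z)}{Z^{5/3}}=p_\infty>0,\qquad |Z^jc_v^{(j)}(Z)|\lesssim_j c_v(Z)\ \text{ for }Z\ge1,\\
\mu\approx\vt^\Lambda,\quad\kappa\approx\vt^\beta,\quad|\vt^j\mu^{(j)}|+|\vt^j\eta^{(j)}|\lesssim_j\vt^\Lambda,\quad|\vt^j\kappa^{(j)}|\lesssim_j\vt^\beta\ \text{ for }\vt\ge1 .
\end{gather*}

Apart from the bounds on higher derivatives, these are standard assumptions of the existence theory. Integrating the definition of $c_v$, we get
\begin{equation}\label{m1}
p=p_\infty\vr^{5/3}+\pi,\qquad\pi=\vr\vt\,q(Z)+\frac a3\vt^4,\qquad q(Z)=\frac49\int_1^\infty c_v(Z\tau)\tau^{-5/3}\,d\tau ,
\end{equation}
and all $Z^jq^{(j)}(Z)$ are bounded for $Z\ge1$. The choice $c_v=\frac32$ gives $p=p_\infty\vr^{5/3}+\vr\vt+\frac a3\vt^4$. The choice $c_v=\frac32(1+Z)^{-2/3}$ also complies with the Third law of thermodynamics, which is required in \cite{FS}.

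For smooth solutions, \eqref{i3} becomes
\begin{equation}\label{m2}
(\vr c_v+4a\vt^3)(\partial_t+\vu\cdot\nabla)\vt-\Div(\kappa\nabla\vt)=\bS:\nabla\vu-\tfrac23\vt(\vr c_v+2a\vt^3)\Div\vu .
\end{equation}

\subsection{Classical solutions}

With $\vz=(\vu,\vt)$, the system takes the form
\begin{equation}\label{m3}
\partial_t\vr+\Div(\vr\vu)=0,\qquad\partial_t\vz=\mathbb A(\vr,\vt)\nabla^2\vz+\mathbf F(x,\vr,\vz,\nabla\vr,\nabla\vz).
\end{equation}
Here $\mathbb A\nabla^2$ consists of a Lam\'e operator and a positive multiple of the Laplacian. The function $\mathbf F$ is smooth, and it contains $\nabla\vr$ only through the term $\vr^{-1}\partial_\vr p\,\nabla\vr$.

\begin{Definition}[{\bf Admissible state}]
A triple $(\vr,\vu,\vt)$ with $\vr,\vt>0$ on $\Ov\Omega$ is \emph{compatible} if it satisfies \eqref{i4} and $\mathbb A\nabla^2\vz+\mathbf F=0$ on $\partial\Omega$. It is \emph{admissible} if, in addition, it belongs to $C^\infty(\Ov\Omega)$.
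\end{Definition}

For example, every smooth stationary solution with $\vr,\vt>0$ is admissible. We fix the H\"older exponent $\alpha=\frac12$.

\begin{Proposition}[{\bf Local existence}, Tani \cite{Ta}]\label{LE}
Compatible data with $\vr_0\in C^{1+\alpha}(\Ov\Omega)$, $\vz_0\in C^{2+\alpha}(\Ov\Omega)$ give rise to a unique \emph{classical solution} on a short time interval, with
\[
\vr,\nabla\vr\in C^{\alpha,\alpha/2},\qquad\vz\in C^{2+\alpha,1+\alpha/2},\qquad\vr,\vt>0 .
\]
The length of the interval is bounded below in terms of the norms of the data and of $\min\vr_0$, $\min\vt_0$.
\end{Proposition}

\subsection{Blow up}

\begin{Theorem}[{\bf Finite-time implosion}]\label{MT}
Let Hypothesis {\bf (H)} hold with
\begin{equation}\label{m4}
\beta\ge2,\qquad\beta+1>(5+2\sqrt3)\Lambda .
\end{equation}
Then there is $r\in(\frac54,3-\sqrt3)$ with the following property. Let $(\vr_*,\vu_*,\vt_*)$ be an admissible state, $x_0\in\Omega$ and $\delta>0$. For every sufficiently small $T>0$ there is an admissible state $(\vr_0,\vu_0,\vt_0)$ such that:
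\begin{itemize}
\item[(i)] It has the same mass as $(\vr_*,\vu_*,\vt_*)$, coincides with it outside the ball $B_\delta(x_0)$, and
\[
\|\vr_0-\vr_*\|_{L^3}+\|\vu_0-\vu_*\|_{W^{1,2}}+\|\vt_0-\vt_*\|_{W^{1,2}}<\delta .
\]
\item[(ii)] The classical solution of \eqref{i1}--\eqref{i4} with these data exists on $[0,T)$. With $m$ as in \eqref{i6} and
\begin{equation}\label{m5}
\ell(t)=\big(r(T-t)\big)^{1/r},\qquad R(t,x)=\big(\ell(t)^2+|x-x_0|^2\big)^{1/2},
\end{equation}
it satisfies
\[
\vr\approx R^{-3(r-1)},\qquad\vt\approx R^{-m},\qquad|\vu|\lesssim R^{1-r}\qquad\text{in }[0,T)\times\Omega .
\]
\item[(iii)] As $t\to T$, the functions $\ell^{r-1}\big(\vu,\sqrt{15p_\infty}\,\vr^{1/3}\big)(t,x_0+\ell y)$ converge, locally uniformly in $y\in\R^3$, to the profile of Proposition~\ref{PR}.
\end{itemize}
In particular, $\vr$, $\vu$ and $\vt$ all become unbounded at $(T,x_0)$.
\end{Theorem}

Condition \eqref{m4} allows every $\beta\ge2$ for constant viscosity, every $\beta>6$ if $\Lambda\le\frac45$, and every $\beta>4+2\sqrt3\approx7.46$ if $\Lambda=1$. The last case lies within the scope of the attractor theory.

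\begin{Corollary}[{\bf Weak solutions are singular}]\label{MC}
In addition to {\bf (H)}, assume the hypotheses of \cite{CF,FS}:
\begin{itemize}
\item $a>0$, $P\in C^1[0,\infty)$, $P(0)=0$, $P'(0)>0$, and $\int_1^\infty c_v(Z)Z^{-1}dZ<\infty$;
\item $\mu\approx1+\vt$, $|\mu'|\lesssim1$, $\eta\lesssim1+\vt$ and $\kappa\approx1+\vt^\beta$ for all $\vt>0$.
\end{itemize}
Let $\beta>4+2\sqrt3$ and $M>0$. Then the set
\[
\Big\{(\vr,\vu,\vt)\in L^3\times L^6\times L^6\ \Big|\ \vr,\vt\ge0,\ \int_\Omega\vr\,dx=M\Big\}
\]
contains a dense subset of admissible data for which \emph{every} global weak solution has unbounded density, velocity and temperature on the time interval $(0,1)$.
\end{Corollary}

\section{Self-similar variables}\label{E}

From now on, $x_0=0$ and $B_d=B_d(0)$. Set $\sigma=\sqrt{15p_\infty}\,\vr^{1/3}$, $V=(\vu,\sigma)$ and $\cJ V=(\nabla\sigma,\Div\vu)$. By \eqref{m1}, equations \eqref{i1}, \eqref{i2} read
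\begin{equation}\label{e1}
\mathcal E(V):=\partial_tV+\vu\cdot\nabla V+\tfrac13\sigma\cJ V=\big(\vr^{-1}\Div\bT+\nabla G,\,0\big),\qquad\bT=\bS-\pi\mathbb I .
\end{equation}
With $\ell$ given by \eqref{m5}, put
\[
s=-\log\ell,\qquad y=x/\ell,\qquad V=\ell^{1-r}W(s,y),\qquad W=(\vU,\Sigma).
\]
Then $\ell'=-\ell^{1-r}$ and $R=\ell\jy$, where $\jy=(1+|y|^2)^{1/2}$. Moreover,
\begin{equation}\label{e2}
\ell^{2r-1}\mathcal E(V)=\partial_sW+(r-1)W+(y+\vU)\cdot\nabla W+\tfrac13\Sigma\cJ W .
\end{equation}

\subsection{The profile}

\begin{Proposition}[{\bf Euler profile}, {\cite[Theorems 1.1 and 2.1]{SWWZ}}]\label{PR}
For a sequence of exponents $r<3-\sqrt3$ converging to $3-\sqrt3$, the right-hand side of \eqref{e2} vanishes on a stationary field $\Ov W=(\Ov\vU,\Ov\Sigma)\in C^\infty(\R^3)$ of the form $\Ov\vU=U(z)y/z$, $\Ov\Sigma=S(z)$, $z=|y|$. It satisfies, with some $\gamma_0>0$,
\begin{gather}
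\Ov\Sigma\gtrsim\jy^{1-r},\qquad|\nabla^j\Ov W|\lesssim_j\jy^{1-r-j}\quad(j\ge0),\label{e3}\\
1+\min\{U',U/z\}-\tfrac13|S'|\ge\gamma_0,\label{e4}\\
-9zU(z)>S(z)^2\quad\text{for }z>1 .\label{e5}
\end{gather}
\end{Proposition}

In the notation of \cite{SWWZ}, where $U=-zw$ and $S=3z\sigma$, inequality \eqref{e5} follows from their bound $w>a(1+a)\sigma^2$. Their constant $a$ tends to $\sqrt3$ along the sequence. The proof in \cite{SWWZ} uses a computer to check the sign of one number.

We need the profile to produce viscous heat at all large scales.

\begin{Lemma}[{\bf Shear}]\label{SH}
There is $Y_0\ge1$ such that $|\mathbb D_0\Ov\vU|\gtrsim|y|^{-r}$ for $|y|\ge Y_0$.
\end{Lemma}

\begin{proof}
By the profile equations and \eqref{e3}, both $zU'+(r-1)U$ and $zS'+(r-1)S$ are $O(z^{1-2r})$. Hence $z^{r-1}U\to U_\infty$ and $z^{r-1}S\to S_\infty>0$. The momentum equation gives
\[
z^{r-1}U(z)=U_\infty+\int_z^\infty\tau^{r-2}\big(UU'+\tfrac13SS'\big)\,d\tau .
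\]
If $U_\infty=0$, then $U\sim-\frac{r-1}{3r}S_\infty^2z^{1-2r}$. Thus $-9zU/S^2\to3(r-1)/r<1$, contrary to \eqref{e5}. Therefore $U_\infty\ne0$, and
\[
|\mathbb D_0\Ov\vU|=\sqrt{2/3}\,|U'-U/z|\sim\sqrt{2/3}\,r|U_\infty|z^{-r}.\qedhere
\]
\end{proof}

\subsection{Exponents}

With $m$ as in \eqref{i6}, set
\[
n=m(\beta+1)=2(r-1)+\Lambda m,\qquad\ep=4r-5-\Lambda m,\qquad\varsigma=m\beta-(4r-5).
\]
For $r=3-\sqrt3$ we have $4r-5=(r-1)^2$, and $\ep>0$ is equivalent to the second condition in \eqref{m4}. We may therefore fix $r$ in Proposition~\ref{PR} so that $\ep>0$. Then $\frac54<r<\frac43$. Since \eqref{m4} implies $\beta+1-\Lambda>2$, we obtain
\begin{equation}\label{e6}
0<m<r-1,\qquad0<n<1,\qquad0<\ep<\tfrac13,\qquad\varsigma>0 .
\end{equation}
Indeed, $n<6r-7$ and $m\beta\ge2(r-1)-m>r-1>4r-5$.

\subsection{Notation}

For $\nu\ge0$ we use the weighted norms
\[
\|w\|_{\nu,j}^2=\sum_{i\le j}\int_{\R^3}\jy^{2(i+r-1-\nu)-3}|\nabla^iw|^2\,dy ,
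\]
with the scalar products $\langle\cdot,\cdot\rangle_{\nu,j}$. Here $|\nabla^iw|$ is the Euclidean norm of the full tensor of derivatives. The norms decrease as $\nu$ increases. We also use the scale-invariant local norms
\[
[F]_j(y)=\|F(y+\jy\,\cdot)\|_{H^j(B_{1/8})} .
\]
In the variable $x$, the same quantity is $\|F(x+R\,\cdot)\|_{H^j(B_{1/8})}$. For $j\ge2$, the local norms obey the usual product and composition rules of the algebra $H^j(B_{1/8})$. By Fubini's theorem and Sobolev's embedding,
\begin{equation}\label{e7}
\|w\|_{\nu,j}^2\approx\int\jy^{2(r-1-\nu)-3}[w]_j^2\,dy,\qquad
[w]_j\lesssim\jy^{\nu+1-r}\|w\|_{\nu,j},\qquad
\jy^i|\nabla^iw|\lesssim[w]_{i+2} .
\end{equation}

\section{Linear stability}\label{L}

For $w=(\vv,\varphi)$, the linearization of \eqref{e2} at $\Ov W$ is $\partial_sw-\cL w$, where
\[
\cL w=-(r-1)w-(y+\Ov\vU)\cdot\nabla w-\tfrac13\Ov\Sigma\cJ w-\vv\cdot\nabla\Ov W-\tfrac13\varphi\cJ\Ov W .
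\]

\begin{Lemma}[{\bf Dissipativity}]\label{DI}
Let $w\in C_c^\infty(\R^3;\R^4)$. For all $j$ and $\nu\ge0$,
\begin{equation}\label{l1}
\langle\cL w,w\rangle_{\nu,j}\le-\nu\|w\|_{\nu,j}^2+C\|w\|_{\nu+r/2,j}^2 .
\end{equation}
There is $j_0$ such that for each $j\ge j_0$ one can find constants $N,Y,C$ with the following property. The norm $\tn{w}_j^2=\|w\|_{\ep,j}^2+N\|\nabla^jw\|_{L^2}^2$ is equivalent to $\|w\|_{\ep,j}$, and its scalar product satisfies
\begin{equation}\label{l2}
(\!(\cL w,w)\!)_j\le-\tfrac34\ep\,\tn{w}_j^2+C\|w\|_{L^2(B_Y)}^2 .
\end{equation}
\end{Lemma}

\begin{proof}
Apply $\nabla^i$ to $\cL w$ and integrate against $\omega\nabla^iw$, where $\omega=\jy^{2(i+r-1-\nu)-3}$. The part $-(r-1)-y\cdot\nabla$ contributes $\omega|\nabla^iw|^2$ multiplied by
\[
-(r-1)-i+\tfrac32+\tfrac12y\cdot\nabla\log\omega=-\nu+O(\jy^{-2}).
\]
The remaining first order part is symmetric. After one integration by parts, \eqref{e3} shows that all other terms carry an additional factor $\jy^{-r}$. This proves \eqref{l1}.

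Next, we estimate $\int\nabla^j\cL w\cdot\nabla^jw$ without weight. The terms with a factor $\nabla^iw$, $i<j$, have coefficients $O(\jy^{i-j-r})$. They are bounded by $C_j\|w\|_{1,j-1}\|\nabla^jw\|_{L^2}$.

The terms quadratic in $\nabla^jw$ are of two kinds. Those in which no derivative is commuted onto the coefficients of the first order part are bounded by $C_0\|\nabla^jw\|_{L^2}^2$, with $C_0$ independent of $j$. The others sum to
\[
-j\sum_{I}\int\Big((\delta_{kl}+\partial_k\Ov U_l)\,\partial_lw_I\cdot\partial_kw_I
+\tfrac13\partial_k\Ov\Sigma\,\big(\partial_k\vv_I\cdot\nabla\varphi_I+\partial_k\varphi_I\Div\vv_I\big)\Big)dy .
\]
Here $w_I=(\vv_I,\varphi_I)$ runs through the components of $\nabla^{j-1}w$, and we sum over $k,l$. We have
\[
\partial_k\varphi\Div\vv-\partial_k\vv\cdot\nabla\varphi=\Div(\vv\,\partial_k\varphi)-\partial_k(\vv\cdot\nabla\varphi).
\]
Up to a lower order term of the type already considered, the expression containing $\Ov\Sigma$ may thus be replaced by $\frac23\partial_k\Ov\Sigma\,\partial_k\vv_I\cdot\nabla\varphi_I$. This is bounded by $\frac13|S'||\nabla w_I|^2$. The matrix $\mathbb I+\nabla\Ov\vU$ is symmetric, with eigenvalues $1+U'$ and $1+U/z$. By \eqref{e4}, the integrand is then at least $\gamma_0|\nabla w_I|^2$. If $\gamma_0j\ge C_0+2$ and $j\ge2$, we conclude that
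\begin{equation}\label{l3}
\int\nabla^j\cL w\cdot\nabla^jw\,dy\le-\|\nabla^jw\|_{L^2}^2+C\|w\|_{1,j-1}^2 .
\end{equation}

Finally, split $\R^3$ into a large ball and its complement, and interpolate in the ball. For each $\tau>0$ there are $Y,C$ such that
\begin{align*}
\|w\|_{\ep+r/2,j}^2&\le\tau\|w\|_{\ep,j}^2+C\|\nabla^jw\|_{L^2}^2+C\|w\|_{L^2(B_Y)}^2,\\
\|w\|_{1,j-1}^2&\le\tau\|w\|_{\ep,j}^2+C\|w\|_{L^2(B_Y)}^2 .
\end{align*}
Insert the first inequality in \eqref{l1} with $\nu=\ep$, and add \eqref{l3} multiplied by a large $N$. The second inequality, with $\tau$ small in terms of $N$, yields \eqref{l2}.
\end{proof}

We fix $k\ge\max\{8,j_0+2\}$ and denote by $X$ the completion of $C_c^\infty$ in the norm $\tn{\cdot}_{k-2}$.

\begin{Lemma}[{\bf Spectral splitting}]\label{SP}
The closure of $\cL$ generates a $C_0$-semigroup on $X$. There are $b\in(0,\ep/2)$, numbers $b_-<b<b_+$, a bounded projection $\Pi$ of finite rank commuting with the semigroup, and a Euclidean norm $|\cdot|$ on $\Pi X$ such that
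\[
\|e^{s\cL}(I-\Pi)\|_{X\to X}\lesssim e^{-b_+s}\quad(s\ge0),\qquad\cL\xi\cdot\xi\ge-b_-|\xi|^2\quad(\xi\in\Pi X).
\]
Moreover, $\Pi$ maps some subspace $\mathcal Z\subset C_c^\infty$ isomorphically onto $\Pi X$.
\end{Lemma}

\begin{proof}
The system $\partial_sw=\cL w$ is symmetric hyperbolic, and its speeds grow at most linearly in $y$. It is therefore well posed in $C_c^\infty$. By \eqref{l2}, its solution operator extends to a $C_0$-semigroup on $X$, with $C_c^\infty$ as a core.

The last term in \eqref{l2} equals $(\!(\mathcal Kw,w)\!)_{k-2}$ for a compact operator $\mathcal K$. Hence $\|e^{s(\cL-\mathcal K)}\|\le e^{-3\ep s/4}$, and $e^{s\cL}-e^{s(\cL-\mathcal K)}$ is compact by Duhamel's formula. The essential growth bound of $e^{s\cL}$ is thus at most $-\frac34\ep$.

Consequently, the spectrum in $\{\operatorname{Re}\ge-\ep/2\}$ consists of finitely many eigenvalues of finite algebraic multiplicity, see \cite[Sections IV.2 and V.3]{EN}. Choose $b$ so that none of them has real part $-b$. Let $\Pi$ be the spectral projection onto those with real part greater than $-b$. The first bound follows from the same reference, and the second from the Jordan form. Finally, $\Pi(C_c^\infty)$ is dense in the finite-dimensional space $\Pi X$, so it equals $\Pi X$.
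\end{proof}

\section{A priori estimates}\label{A}

We shall choose, in this order, a small $\iota>0$, a large $\lambda$, a small radius $d$, and a small $T$. Constants never depend on $T$, on the length of the interval considered, or on the parameter $\xi$ below. Once $d$ is fixed, they may depend on $d$. We always assume $\ell_0:=\ell(0)\le d$.

\subsection{Initial data}

We may assume $\Ov B_\delta\subset\Omega$ and $20d<\delta$. Let
\[
\xi\in\mathcal B:=\{\xi\in\mathcal Z\ |\ |\Pi\xi|\le\ell_0^b\}.
\]
For small $T$, the function $\xi(x/\ell_0)$ is supported in $B_{d/2}$, and $|\xi|\le\frac12\Ov\Sigma$ pointwise. Define a state $\mathcal U^{\rm in}=(\vr,\vu,\vt)$ on $\R^3$ by
\[
(\vu,\sigma)=\ell_0^{1-r}(\Ov W+\xi)(x/\ell_0),\qquad\vt=R(0,x)^{-m}.
\]
Let $\chi_0$ be a cut-off function at scale $d$, equal to $1$ on $B_{9d}$ and supported in $B_{10d}$. Fix $\psi_0\in C_c^\infty(B_\delta\setminus\Ov B_{\delta/2})$ with integral $1$. We set
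\begin{equation}\label{a1}
(\vr_0,\vu_0,\vt_0)=\chi_0\,\mathcal U^{\rm in}+(1-\chi_0)(\vr_*,\vu_*,\vt_*)-(M_0\psi_0,0,0),
\end{equation}
where the constant $M_0=O(d^{6-3r})$ restores the mass.

We have $9(r-1)<3$ and $2(m+1)<2r<3$. Hence, for small $d$, the state \eqref{a1} is admissible and satisfies part (i) of Theorem~\ref{MT}. It depends continuously on $\xi$. Outside $B_{d/2}$, it is bounded in every $C^j$, with $\vr_0,\vt_0\gtrsim1$, uniformly in $T$ and $\xi$.

Consider the classical solution with the data \eqref{a1}. Take a cut-off function $\chi$, equal to $1$ on $B_{8d}$ and supported in $B_{9d}$, and put
\[
w(s,y)=(\vv,\varphi)=\chi(\ell y)\,(W-\Ov W)(s,y),\qquad w|_{t=0}=\xi .
\]
The next lemma shows, in particular, that $w$ is smooth in $y$, and that all its spatial derivatives are continuously differentiable in time.

\begin{Lemma}[{\bf Interior regularity}]\label{IR}
Let $(\vr,\vz)$ be a classical solution on $[0,t_1]$, $t_1\le1$, with smooth initial data. Let $O'\Subset O\Subset\Omega$ be smooth open sets, and let $O'_t$, $O_t$ be their images under the flow of $\vu$. For each $j$, the quantity $\sup_t\|(\vr,\vz)\|_{H^j(O_t')}$ is bounded in terms of $j,O,O'$, the $H^j(O)$-norm of the data, and the suprema of $1/\vr$, $1/\vt$, $\vr$, $|\nabla\vr|$, $|\vz|$, $|\nabla\vz|$, $|\nabla^2\vz|$ over the sets $O_t$.
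\end{Lemma}

\begin{proof}
Suppose that $\vr$ is bounded in $L^\infty H^j$ and $\vz$ in $L^\infty H^j\cap L^2H^{j+1}$ on the image of an intermediate set. This is true for $j=1$. Let $\zeta$ be a cut-off function supported in that set and transported by the flow. Then $\partial_t\zeta$, $\nabla\zeta$, $\nabla^2\zeta$ are bounded. Put
\[
\psi=\|\zeta\nabla^{j+1}\vr\|_{L^2},\qquad\Psi=\|\nabla^2(\zeta\nabla^j\vz)\|_{L^2},\qquad g=1+\|\vz\|_{H^{j+1}}\in L^2(0,t_1).
\]
Differentiate the two equations in \eqref{m3} respectively $j+1$ and $j$ times. As $\nabla\vr$ and $\nabla^2\vz$ are bounded, Moser's product inequalities give
\[
\psi'\lesssim\psi+\Psi+g,\qquad\|(\partial_t-\mathbb A\nabla^2)(\zeta\nabla^j\vz)\|_{L^2}\lesssim\psi+g .
\]
By the parabolic energy estimate,
\[
\|\zeta\nabla^j\vz(t)\|_{H^1}^2+\int_0^t\Psi^2\lesssim1+\int_0^t\psi^2 .
\]
Gronwall's lemma bounds $\psi$, and the induction hypothesis follows for $j+1$ on a smaller set. The computation is justified by replacing one derivative by a difference quotient.
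\end{proof}

In the rest of this section we impose the following hypothesis.

\medskip\noindent{\bf Hypothesis (A).} The classical solution exists on $[0,t_1]$, $t_1<T$, and on this interval
\[
\|w\|_{0,k}\le\iota,\qquad\tfrac12\le R^m\vt\le2\ \text{ for }|x|=6d .
\]

By \eqref{e3}, \eqref{e7} and Lemma~\ref{SH}, we can fix $\iota$ so small that {\bf (A)} implies, for $|x|\le6d$,
\begin{equation}\label{a2}
\vr\approx[\vr]_k\approx R^{-3(r-1)},\qquad[\vu]_k\lesssim R^{1-r},\qquad|\mathbb D_0\vu|\gtrsim R^{-r}\ \text{ if }|y|\ge Y_0 .
\end{equation}
The constants in \eqref{a2} are independent of $d$.

\subsection{Temperature}

\begin{Lemma}[{\bf Temperature bounds}]\label{TE}
If $d$ is small enough, then {\bf (A)} implies
\[
\vt\approx R^{-m}\ \text{ for }|x|\le6d,\qquad[\vt]_k\lesssim R^{-m}\ \text{ for }|x|\le4d .
\]
\end{Lemma}

\begin{proof}
Set $K=1+\int_1^\vt\kappa(\tau)\,d\tau$, so that $K\approx\vt^{\beta+1}$ for $\vt\ge1$. With $D_t=\partial_t+\vu\cdot\nabla$, equation \eqref{m2} reads
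\begin{equation}\label{a3}
\mathcal C\,D_tK-\Delta K=\bS:\nabla\vu-Q,\qquad
\mathcal C=\frac{\vr c_v+4a\vt^3}{\kappa},\qquad Q=\tfrac23\vt(\vr c_v+2a\vt^3)\Div\vu .
\end{equation}

\emph{Barriers.} Choose a smooth $h>0$ on $\R^3$ with $h=1+|y|^2$ for $|y|\le Y_0$ and $h=|y|^{-n}$ for $|y|\ge2Y_0$. Put
\[
K^+=\lambda R^{-n},\qquad K^-=\lambda^{-1}\ell^{-n}h(x/\ell)\approx\lambda^{-1}R^{-n}.
\]
For large $\lambda$, we have $K^-<K<K^+$ at $t=0$ and on $|x|=6d$. Suppose that $K$ touches one of the barriers, and consider a first contact point. At this point
\[
\vt\approx\lambda^{\pm1/(\beta+1)}R^{-m},
\]
and $\vt\ge1$ if $d$ is small in terms of $\lambda$.

Since $|\partial_tR|=\ell^{2-r}/R\le R^{1-r}$, and since $K^-$ is independent of $t$ for $|y|\ge2Y_0$, we have $|D_tK^\pm|\le C_\lambda R^{-n-r}$. By \eqref{e6} and \eqref{a2}, $\vt^3\le C_\lambda\vr$. Therefore, at the contact point,
\begin{equation}\label{a4}
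\mathcal C\le C_\lambda R^{r-2+\varsigma},\qquad|\mathcal C\,D_tK^\pm|+|Q|\le C_\lambda R^{-n-2+\varsigma}.
\end{equation}
Recall also that $n+2=2r+\Lambda m$.

If $K=K^+$, then $\mathcal C\,D_tK^+-\Delta K^+\le\bS:\nabla\vu-Q$. In three dimensions, $-\Delta R^{-n}\ge n(1-n)R^{-n-2}$. Hence
\begin{equation}\label{a5}
n(1-n)\lambda\le C\lambda^{\Lambda/(\beta+1)}+C_\lambda R^\varsigma .
\end{equation}
If $K=K^-$, then $\mathcal C\,D_tK^--\Delta K^-\ge\bS:\nabla\vu-Q$. For $|y|\le Y_0$ we use $\Delta h=6$ and $\bS:\nabla\vu\ge0$. For $|y|\ge Y_0$ we use $|\Delta h|\lesssim\jy^{-n-2}$ and $\bS:\nabla\vu\ge2\mu|\mathbb D_0\vu|^2$, together with \eqref{a2}. We obtain, respectively,
\begin{equation}\label{a6}
c\lambda^{-1}\le C_\lambda R^\varsigma,\qquad c\lambda^{-\Lambda/(\beta+1)}\le C\lambda^{-1}+C_\lambda R^\varsigma ,
\end{equation}
with $c>0$ and $C$ independent of $\lambda$ and $d$.

Now $\Lambda<\beta+1$ and $R\le7d$. The inequalities \eqref{a5}, \eqref{a6} all fail if we choose first $\lambda$ large and then $d$ small. Thus $K^-<K<K^+$, and $\vt\approx R^{-m}$ in $B_{6d}$. Since $m<r-1$, we may also assume that $\vt\ge1$ and $Z\ge1$ there.

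\emph{Derivatives.} Fix a point $(t_*,x_*)$ with $|x_*|\le4d$. Let $R_*$ and $\mathcal C_*$ be the values of $R$ and $\mathcal C$ at this point. The diffusive time $\tau_*=\mathcal C_*R_*^2$ satisfies $\tau_*\lesssim R_*^{r+\varsigma}$, by the first bound in \eqref{a4}. Since $|\partial_tR^r|\le r$, we have $R\approx R_*$ in the cylinder
\[
|x-x_*|<R_*/4,\qquad\max\{0,t_*-\tau_*\}\le t\le t_* .
\]
Introduce
\[
x'=\frac{x-x_*}{R_*},\quad t'=\frac{t-t_*}{\tau_*},\quad\vr'=R_*^{3(r-1)}\vr,\quad\vu'=R_*^{r-1}\vu,\quad K'=R_*^nK .
\]
Then $\vr'\approx K'\approx1$, and $\vr',\vu'$ are bounded in $L^\infty H^k$ by \eqref{a2}. By \eqref{i1}, $\vr'$ is Lipschitz in $(t',x')$. Equation \eqref{a3} becomes
\begin{equation}\label{a7}
\partial_{t'}K'=\mathsf a(\vr',K')\Delta K'-\tau_*R_*^{-r}\,\vu'\cdot\nabla K'+\mathsf f(\vr',K',\nabla\vu'),
\end{equation}
where $\mathsf a=\mathcal C_*/\mathcal C$ and $\mathsf f=\mathsf a\,R_*^{n+2}(\bS:\nabla\vu-Q)$. Hypothesis {\bf (H)} gives
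\[
|(\vr\partial_\vr)^i(\vt\partial_\vt)^j\mathcal C|\lesssim\mathcal C\qquad\text{for }\vt,Z\ge1 .
\]
Hence $\mathsf a\approx1$. Moreover, $\mathsf a$ and $\mathsf f$ are smooth functions of their arguments, with bounds independent of $(t_*,x_*)$.

We now apply interior parabolic estimates \cite{Li} on a finite sequence of shrinking cylinders. If the cylinders reach $t=0$, we use the estimates up to the initial time. This is possible because the rescaled initial value of $K'$ is bounded in every $C^j$.

The Krylov--Safonov estimate shows that $K'$, and hence $\mathsf a$, is H\"older continuous. The $W^{2,1}_p$-estimate with large $p$, applied to \eqref{a7} and then to its gradient, bounds $\nabla K'$ and $\nabla^2K'$. Next, differentiate \eqref{a7} $j$ times, $j\le k-1$. By Moser's inequalities,
\[
\|(\partial_{t'}-\mathsf a\Delta)\nabla^jK'\|_{L^2}\lesssim1+\|K'\|_{H^{j+1}} .
\]
Thus a bound for $K'$ in $L^2H^{j+1}$ yields a bound in $L^\infty H^{j+1}\cap L^2H^{j+2}$ on a smaller cylinder. For $j=k-1$, we get $\|K'\|_{H^k(B_{1/8})}\lesssim1$ at $t'=0$. Finally, by {\bf (H)}, $R_*^m\vt$ is a smooth function of $K'$, with uniform bounds.
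\end{proof}

The radius $d$ is now fixed.

\subsection{Exterior region}

\begin{Lemma}[{\bf Exterior bounds}]\label{EX}
Let {\bf (A)} hold and let $T$ be small enough. Then the norms in Proposition~\ref{LE}, as well as $1/\vr$ and $1/\vt$, are bounded on $[0,t_1]\times(\Ov\Omega\setminus B_d)$. On this set $|\vt-\vt_0|\lesssim T$. Moreover,
\begin{equation}\label{a8}
\sup_{t\le t_1}\|(\vr,\vu,\vt)\|_{H^{k+2}(B_{9d}\setminus B_{2d})}\lesssim1 .
\end{equation}
\end{Lemma}

\begin{proof}
Let $\zeta_1$ be a cut-off function vanishing on $B_{d/2}$ and equal to $1$ outside $B_d$. The triple
\[
(\tilde\vr,\tilde\vz)=\zeta_1(\vr,\vu,\vt)+(1-\zeta_1)(1,0,1)
\]
solves \eqref{m3}, \eqref{i4} in $\Omega$, with additional sources supported in $\Ov B_d$. By \eqref{a2}, Lemma~\ref{TE}, the equations and $k\ge8$, these sources are bounded in $C^2$ with respect to $x$ and are uniformly Lipschitz in $t$. The initial values are smooth and compatible, with uniform bounds.

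On $[0,t]\times\Ov\Omega$, let
\[
\mathcal N(t)=\|(\tilde\vr,\nabla\tilde\vr)\|_{C^{\alpha,\alpha/2}}+\|\tilde\vz\|_{C^{2+\alpha,1+\alpha/2}}<\infty .
\]
Let $\mathcal N_0(t)$ be the supremum over the same set of the sum of $1/\tilde\vr$, $1/\tilde\vt$, $\tilde\vr$, $|\nabla\tilde\vr|$, $|\tilde\vz|$, $|\nabla\tilde\vz|$, $|\nabla^2\tilde\vz|$ and $|\partial_t\tilde\vz|$. It is continuous in $t$.

Suppose $\mathcal N_0(t)\le N$. By interpolation, $\tilde\vr$, $\tilde\vz$ and $\nabla\tilde\vz$ differ from their initial values by at most $C_Nt^{1/4}$ in $C^{\alpha,\alpha/2}$. In particular, for small $t$, the functions $\tilde\vr$, $\tilde\vt$ stay in a compact subset of $(0,\infty)$ independent of $N$. Integrating the equation for $\nabla\tilde\vr$ along characteristics, we get
\[
\|\nabla\tilde\vr\|_{C^{\alpha,\alpha/2}}\le C+C_Nt^{1/4}(1+\mathcal N(t)).
\]
Now apply the Schauder estimate for the Dirichlet problem to $\tilde\vz$, with $\mathbb A$ frozen at $t=0$. It gives
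\[
\mathcal N(t)\le C_1+C_Nt^{1/4}(1+\mathcal N(t)),
\]
with $C_1$ independent of $N$. For small $T$, it follows that $\mathcal N(t)\le2C_1$. Hence $\mathcal N_0(t)\le C_2$, with $C_2$ independent of $N$. We may assume $C_2\ge\mathcal N_0(0)$, and we take $N=2C_2$. By continuity, these bounds hold on the whole interval $[0,t_1]$.

For small $T$, particles outside $B_d$ move by less than $d/8$. Lemma~\ref{IR}, with $O=B_{10d}\setminus\Ov B_{3d/2}$, then yields \eqref{a8}.
\end{proof}

\subsection{Energy estimate}

\begin{Lemma}[{\bf Perturbation equation}]\label{EN}
Let {\bf (A)} hold and let $T$ be small enough. Then $\partial_sw=\cL w+\mathbf N$, where
\begin{equation}\label{a9}
\|\mathbf N\|_X\lesssim\|w\|_{\ep,k}^2+\ell^\ep .
\end{equation}
Moreover, for $i\le k$, $\nu\ge0$ and $\omega=\jy^{2(i+r-1-\nu)-3}$,
\begin{equation}\label{a10}
\int\omega\,\nabla^i\mathbf N\cdot\nabla^iw\,dy\le C_\nu\big(\|w\|_{\ep,k}\|w\|_{\nu,k}^2+\ell^\ep\big).
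\end{equation}
\end{Lemma}

\begin{proof}
Let $\Ov V=\ell^{1-r}\Ov W(x/\ell)$, so that $\mathcal E(\Ov V)=0$. Take a cut-off function $\zeta\ge0$, equal to $1$ on $B_{2d}$ and supported in $B_{3d}$. Define $E$ by
\[
\mathcal E\big(\Ov V+\chi(V-\Ov V)\big)=\big(\zeta^2\vr^{-1}\Div\bT,\,0\big)+E .
\]
By \eqref{e1}, $E=(\nabla G,0)$ in $B_{2d}$ and $E=0$ outside $B_{9d}$. In between, $E$ is bounded in $H^k$ by \eqref{a8}. In view of \eqref{e2},
\[
\mathbf N=\mathbf Q+\ell^{2r-1}E+(\Phi,0),\qquad
\mathbf Q=-\vv\cdot\nabla w-\tfrac13\varphi\cJ w,\qquad
\Phi=\ell^{2r-1}\zeta^2\vr^{-1}\Div_x\bT .
\]

\emph{The quadratic term.} By \eqref{e7}, $\jy^{-1}[w]_k\lesssim\|w\|_{\ep,k}$. The product rule gives
\[
[\mathbf Q]_{k-1}+\jy^i\big[\nabla^i\mathbf Q+\vv\cdot\nabla\nabla^iw+\tfrac13\varphi\cJ\nabla^iw\big]_0\lesssim\jy^{-1}[w]_k^2\lesssim\|w\|_{\ep,k}[w]_k .
\]
The two terms of order $i+1$ are symmetric, and we integrate them by parts. Thus $\mathbf Q$ satisfies \eqref{a9} and \eqref{a10}.

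\emph{The term $E$.} We have $[E]_k\lesssim1$, and $[E]_k=0$ unless $R\lesssim1$. Hence
\begin{equation}\label{a11}
[\ell^{2r-1}E]_k\lesssim\ell^\ep\jy^{1-2r+\ep}.
\end{equation}
As $\ep<r$, this gives $\|\ell^{2r-1}E\|_{0,k}\lesssim\ell^\ep$. Since $\|w\|_{0,k}\le\iota$, this suffices for both estimates.

\emph{The stress.} From \eqref{m1}, \eqref{a2} and Lemma~\ref{TE}, we obtain
\[
[\pi]_k\lesssim R^{-3(r-1)-m}\lesssim R^{-4(r-1)}\lesssim R^{-r-\Lambda m}\qquad\text{for }|x|\le4d ,
\]
because $m<r-1$ and $r<\frac43$. The thermal and radiative pressure can therefore be treated as part of the viscous stress. Set
\[
\hat\vr=\ell^{3(r-1)}\vr,\qquad(\hat\mu,\hat\eta)=\ell^{\Lambda m}(\mu,\eta)(\vt),\qquad\hat\bT=\ell^{r+\Lambda m}\bT,\qquad\mathfrak b=\zeta^2/\hat\vr .
\]
In the variable $y$, we then have
\[
\Phi=\ell^\ep\,\mathfrak b\Div\hat\bT,\qquad\hat\bT=\hat\bS(\vv)+\bT_1,\qquad\hat\bS(\vv)=2\hat\mu\,\mathbb D_0\vv+\hat\eta\Div\vv\,\mathbb I .
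\]
For $|x|\le4d$,
\begin{gather*}
\hat\mu\approx\jy^{-\Lambda m},\qquad[\hat\mu]_k+[\hat\eta]_k\lesssim\jy^{-\Lambda m},\qquad[\bT_1]_k\lesssim\jy^{-r-\Lambda m},\\
[\vv]_k\lesssim\jy^{1-r},\qquad[\mathfrak b]_k\lesssim\jy^{3r-3},\qquad|\nabla\mathfrak b|\lesssim\zeta\jy^{3r-4}.
\end{gather*}
Consequently, $[\Phi]_{k-2}$ is bounded by the right-hand side of \eqref{a11}. This proves \eqref{a9}. After at most one integration by parts, it also proves \eqref{a10} for $i\le k-1$.

Let $i=k$, and let $\partial$ run through the derivatives of order $k$. Denote by $\cO$ any quantity with $[\cO]_0\lesssim1$, and set
\[
\mathsf h=\zeta\jy^{r+k}|\nabla^{k+1}\vv|,\qquad\varpi=\jy^{\ep-r-2\nu-3}.
\]
Since $\ep<r$, we have $\int\varpi|\cO|^2dy\lesssim1$. By Leibniz' rule, on the support of $\zeta$,
\begin{align*}
\partial\hat\bT&=\hat\bS(\partial\vv)+\jy^{-r-\Lambda m-k}\cO,\qquad\partial\vv=\jy^{1-r-k}\cO,\\
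\big|\partial(\mathfrak b\Div\hat\bT)-\mathfrak b\Div\partial\hat\bT\big|&\lesssim\jy^{2r-4-\Lambda m-k}(\mathsf h+|\cO|).
\end{align*}
In the last line, $\nabla^{k+1}\vv$ occurs only in the product $\nabla\mathfrak b\,\nabla^k\hat\bT$, which contains the factor $\zeta$. Integrating by parts and using $\hat\eta\ge0$, we find
\[
\ell^{-\ep}\int\omega\,\nabla^k\Phi\cdot\nabla^k\vv\,dy\le-2\sum_\partial\int\omega\mathfrak b\hat\mu\,|\mathbb D_0\partial\vv|^2dy+C\int\varpi\big(\mathsf h|\cO|+|\cO|^2\big)dy .
\]
For compactly supported $\mathbf f$, we have
\[
2\int|\mathbb D_0\mathbf f|^2=\int|\nabla\mathbf f|^2+\frac13\int(\Div\mathbf f)^2 .
\]
Applied to $\mathbf f=\zeta(\omega\hat\mu/\hat\vr)^{1/2}\partial\vv$, this identity gives
\[
\sum_\partial\int\omega\mathfrak b\hat\mu\,|\mathbb D_0\partial\vv|^2dy\ge c\int\varpi\,\mathsf h^2dy-C\int\varpi|\cO|^2dy .
\]
By Young's inequality, $\int\omega\,\nabla^k\Phi\cdot\nabla^k\vv\,dy\le C\ell^\ep$, which completes the proof.
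\end{proof}

\section{Proof of Theorem \ref{MT}}\label{P}

Write $s_0=-\log\ell_0$, and recall that $\ell^b=e^{-bs}$ and $2b<\ep$. As $\mathcal Z$ is finite-dimensional, every norm of $w(s_0)=\xi$ is $O(\ell_0^b)$. For $\xi\in\mathcal B$, let $t(\xi)$ be the supremum of those $t_1\in[0,T)$ for which the classical solution exists on $[0,t_1]$ and satisfies
\begin{equation}\label{p1}
|\Pi w|\le\ell^b\qquad\text{on }[0,t_1].
\end{equation}

\subsection{Step 1}

{\bf We show that there is a constant $A$ such that, for small $T$, condition \eqref{p1} implies Hypothesis (A) together with}
\begin{equation}\label{p2}
\tn{w}_k\le A\ell^b .
\end{equation}

For large $A$ and small $T$, the inequalities in {\bf (A)} and \eqref{p2} are strict at $t=0$. By continuity, it is enough to assume them on $[0,t_1]$ and to show that they are strict there. We take $T$ so small that $A^3\ell_0^b\le1$. The constants below are independent of $A$.

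By \eqref{a9}, $\|\mathbf N\|_X\lesssim A^2\ell^{2b}\le\ell^b$. Duhamel's formula and Lemma~\ref{SP} give
\[
\|(I-\Pi)w(s)\|_X\lesssim e^{-b_+(s-s_0)}e^{-bs_0}+\int_{s_0}^se^{-b_+(s-s')}e^{-bs'}ds'\lesssim\ell^b .
\]
Together with \eqref{p1}, this yields $\|w\|_X\lesssim\ell^b$, which controls the last term in \eqref{l2}.

Next, we use \eqref{l2} with $j=k$ and \eqref{a10} with $\nu=\ep$. For the unweighted part of $\tn{\cdot}_k$, we use \eqref{a10} with $i=k$ and $\nu=k+r-\frac52$. We obtain
\[
\frac12\frac{d}{ds}\tn{w}_k^2\le-\frac34\ep\,\tn{w}_k^2+C\big(\ell^{2b}+A^3\ell^{3b}+\ell^\ep\big)\le-\frac34\ep\,\tn{w}_k^2+Ce^{-2bs}.
\]
Since $\frac32\ep>2b$, it follows that $\tn{w}_k\le C_*\ell^b$. We choose $A=2C_*$.

Similarly, \eqref{l1} and \eqref{a10} with $\nu=0$ give
\[
\frac{d}{ds}\|w\|_{0,k}^2\le C\big(\|w\|_{\ep,k}^2+\iota^2\|w\|_{\ep,k}+\ell^\ep\big)\le CAe^{-bs}.
\]
Hence $\|w\|_{0,k}^2\le CA\ell_0^b<\iota^2$ for small $T$. Finally, by Lemma~\ref{EX}, $R^m\vt\to1$ uniformly on $|x|=6d$ as $T\to0$. This proves the claim.

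Let $t'<T$. By \eqref{a2} and Lemmas~\ref{TE} and~\ref{EX}, the norms in Proposition~\ref{LE}, as well as $1/\vr$ and $1/\vt$, are bounded in $\Ov\Omega$ for $t<\min\{t(\xi),t'\}$, uniformly in $\xi$. Consequently, if $t(\xi)<T$, the solution extends beyond $t(\xi)$, and $|\Pi w|=\ell^b$ at $t=t(\xi)$.

\subsection{Step 2}

{\bf We show that $t(\xi)=T$ for some $\xi\in\mathcal B$.}

If $\Pi=0$, this follows from Step 1. Otherwise, suppose that $t(\xi)<T$ for all $\xi\in\mathcal B$. At any time $t\le t(\xi)$ at which $|\Pi w|=\ell^b$, Lemma~\ref{SP} and \eqref{a9} imply
\[
\frac12\frac{d}{ds}\big(e^{2bs}|\Pi w|^2\big)\ge b-b_--CA^2\ell_0^b>0 ,
\]
provided $T$ is small. Thus $t(\xi)$ is the first time of equality in \eqref{p1}. In particular, $t(\xi)=0$ on $\partial\mathcal B$.

Let $\xi_i\to\xi$ and, along a subsequence, $t(\xi_i)\to t'\in[0,T]$. We use the uniform bounds of Step 1, the Arzel\`a--Ascoli theorem and uniqueness. They show that the solutions with data $\xi_i$ converge to the solution with data $\xi$ on compact subintervals of $[0,t')$. By \eqref{p2} and interpolation, the corresponding functions $w_i$ converge in $X$. Hence $t'\le t(\xi)<T$.

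The $w_i$ are equicontinuous in $X$ up to the times $t(\xi_i)$. Their values at these times therefore converge to the value of $w$ at $t'$. Thus equality holds in \eqref{p1} at $t'$, and $t'=t(\xi)$.

It follows that $\xi\mapsto(\ell^{-b}\Pi w)|_{t=t(\xi)}$ is a continuous map from the ball $\mathcal B$ to the unit sphere of $\Pi X$. On $\partial\mathcal B$, it is the homeomorphism $\ell_0^{-b}\Pi$. This contradicts Brouwer's theorem.

\subsection{Step 3}

{\bf We deduce Theorem~\ref{MT} and Corollary~\ref{MC}.}

Take $\xi$ with $t(\xi)=T$. Part (i) was checked after \eqref{a1}. Hypothesis {\bf (A)} holds for every $t_1<T$, so part (ii) follows from \eqref{a2} and Lemmas~\ref{TE} and~\ref{EX}. Part (iii) follows from \eqref{p2}. As $\Ov\vU\not\equiv0$, it also shows that $\vu$ is unbounded. This proves Theorem~\ref{MT}.

Under the hypotheses of Corollary~\ref{MC}, condition \eqref{m4} holds with $\Lambda=1$. Global weak solutions exist, and each of them coincides with the classical solution as long as the latter exists \cite{CF,FN2}. For the data of Theorem~\ref{MT}, all of them are therefore unbounded near $(T,x_0)$.

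In view of (i), it remains to see that admissible states of mass $M$ are dense. Start from a smooth state with positive density and temperature. In a thin boundary layer, use a cut-off to replace it by
\[
\big(1,\ \mathbf c\,\operatorname{dist}^2(x,\partial\Omega),\ \vt_B+c\,\operatorname{dist}^2(x,\partial\Omega)\big),
\]
where $\mathbf c$, $c$ and $\vt_B$ are extended from $\partial\Omega$ along the normals. The compatibility condition is a linear algebraic system for $(\mathbf c,c)$, which is solvable because $\mathbb A\nabla^2$ is elliptic. The change is bounded and confined to a set of arbitrarily small measure. A small interior correction restores the mass. \qed

\section{Summary and open problems}\label{S}

\begin{enumerate}
\item {\bf Regularity.} In the range \eqref{m4}, degenerate pressure, radiation and growing transport coefficients do not prevent blow up. Under the hypotheses of Corollary~\ref{MC}, singular solutions start arbitrarily close in energy to any smooth positive stationary state.

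\item {\bf Boundedness hypothesis.} Under the same hypotheses, no approximation scheme that converges to weak solutions can have uniformly bounded density, velocity or temperature for all smooth data. For these constitutive relations, an assumption of the type made in \cite{FLSY1,FLSY2} is a genuine restriction.

\item {\bf Limitations.} The construction adjusts finitely many parameters, and we do not claim that the singularity is stable or that it occurs on the attractor itself. It does not cover two space dimensions. For $\Lambda=1$, the range $6<\beta\le4+2\sqrt3$ admitted in \cite{FS} remains open.
\end{enumerate}

\begin{thebibliography}{99}\small

\bibitem{BFM} D. Basari\'c, E. Feireisl, H. Mizerov\'a. Conditional regularity for the Navier--Stokes--Fourier system with Dirichlet boundary conditions. \emph{J. Differential Equations} 365 (2023).

\bibitem{BK} H. Brezis, S. Kamin. Sublinear elliptic equations in $\R^n$. \emph{Manuscripta Math.} 74 (1992).

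\bibitem{BCG} T. Buckmaster, G. Cao-Labora, J. G\'omez-Serrano. Smooth imploding solutions for 3D compressible fluids. \emph{Forum Math. Pi} 13 (2025).

\bibitem{CGSS} G. Cao-Labora, J. G\'omez-Serrano, J. Shi, G. Staffilani. Non-radial implosion for compressible Euler and Navier--Stokes in $\mathbb T^3$ and $\R^3$. arXiv:2310.05325.

\bibitem{CF} N. Chaudhuri, E. Feireisl. Navier--Stokes--Fourier system with Dirichlet boundary conditions. \emph{Appl. Anal.} 101 (2022).

\bibitem{CLZ} G.-Q. G. Chen, L. Liu, S. Zhu. Development of implosions of solutions to the three-dimensional degenerate compressible Navier--Stokes equations. arXiv:2603.10141.

\bibitem{CCSV} J. Chen, G. Cialdea, S. Shkoller, V. Vicol. Vorticity blowup in 2D compressible Euler equations. Preprint, 2024.

\bibitem{EN} K.-J. Engel, R. Nagel. \emph{One-Parameter Semigroups for Linear Evolution Equations}. Springer, 2000.

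\bibitem{FLSY1} E. Feireisl, M. Luk\'a\v cov\'a-Medvi\v dov\'a, B. She, Y. Yuan. Temperature-driven turbulence in compressible fluid flows. arXiv:2603.28158.

\bibitem{FLSY2} E. Feireisl, M. Luk\'a\v cov\'a-Medvi\v dov\'a, B. She, Y. Yuan. Convergence of a finite volume method to weak solutions for the compressible Navier--Stokes--Fourier system. arXiv:2603.20758.

\bibitem{FN1} E. Feireisl, A. Novotn\'y. \emph{Singular Limits in Thermodynamics of Viscous Fluids}. Second edition, Birkh\"auser, 2017.

\bibitem{FN2} E. Feireisl, A. Novotn\'y. \emph{Mathematics of Open Fluid Systems}. Birkh\"auser, 2022.

\bibitem{FS} E. Feireisl, A. \'Swierczewska-Gwiazda. The Rayleigh--B\'enard problem for compressible fluid flows. \emph{Arch. Ration. Mech. Anal.} 247 (2023).

\bibitem{GH} Y. Gu, X. Huang. Implosion for the three-dimensional full compressible Navier--Stokes equations. arXiv:2612.07259.

\bibitem{Li} G. M. Lieberman. \emph{Second Order Parabolic Differential Equations}. World Scientific, 1996.

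\bibitem{MRRS} F. Merle, P. Rapha\"el, I. Rodnianski, J. Szeftel. On the implosion of a compressible fluid I, II. \emph{Ann. of Math.} 196 (2022).

\bibitem{SWWZ} F. Shao, S. Wang, D. Wei, Z. Zhang. Blow-up of the 3-D compressible Navier--Stokes equations for monatomic gases. arXiv:2501.15701.

\bibitem{Ta} A. Tani. On the first initial-boundary value problem of compressible viscous fluid motion. \emph{Publ. RIMS Kyoto Univ.} 13 (1977).

\end{thebibliography}

\end{document}
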